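\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\xcp}{\mathrm{xc}_{\mathrm{psd}}}
\newcommand{\rkp}{\mathrm{rank}_{\mathrm{psd}}}
\newcommand{\rkn}{\mathrm{rank}_{+}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\tr}{\mathrm{tr}}

\title{Exponential Separations between Linear and\\ Semidefinite Lifts of Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lift of a polytope expresses it as the projection of the feasible set of a conic program. It has been an open problem whether semidefinite lifts of polytopes can be exponentially smaller than linear ones. We show that they can, already in the plane. We exhibit an $N$-gon that is described by $O(\log N)$ linear inequalities and two $2\times 2$ semidefinite constraints, while each of its linear lifts has size $\Omega(\sqrt N/\log N)$. The construction certifies every edge by an arithmetic-geometric-mean inequality together with an integrality argument. The relative entropy form of this certificate has a size that does not depend on the exponents, and so we also obtain rational polygons whose relative entropy lifts are exponentially smaller than their semidefinite lifts. Finally, we extend the method to high dimensions and construct rational polytopes, with vertices of polynomial bit size, that have semidefinite lifts of size $n^{O(1)}$ but require linear lifts of size $2^{\Omega(n)}$.
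\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{lift} of a polytope $P\subset\R^d$ over a closed convex cone $\mathcal K$ is a description
\begin{equation}\label{eq:lift}
P=\pi(\mathcal K\cap\mathcal L),
\end{equation}
in which $\mathcal L$ is an affine subspace and $\pi$ is a linear map. A lift turns linear optimization over $P$ into a conic program, and it can be far shorter than the list of facets of $P$. We write $\xc(P)$ for the least $r$ such that $P$ has a lift over $\R^r_+$, and $\xcp(P)$ for the least $r$ such that $P$ has a lift over the $r\times r$ positive semidefinite matrices.

Linear lifts are the diagonal case of semidefinite lifts, so $\xcp(P)\le\xc(P)$. In the other direction, a polytope with $\xcp(P)=r$ has $2^{O(r^2)}$ vertices \cite{FS}, so the gap between the two quantities is at most exponential. Whether a large gap actually occurs is a basic question about the power of semidefinite programming. It is among the open problems of Fawzi, Gouveia, Parrilo, Robinson, and Thomas \cite[Section 9]{FGPRT}; see also the survey \cite{FGPST}. This paper shows that the gap can be exponential.

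\subsection{Our Contributions}

The difficulty is that a nonlinear constraint must do essential work in the lift and yet leave no curvature in the projection. Our certificates for polygons can be phrased in terms of an idea of Chandrasekaran and Shah \cite{CS} from signomial optimization, which we use for our second result. A nonnegative sum of exponentials with one negative coefficient is certified by an arithmetic-geometric-mean (AM/GM) inequality, and these certificates have a convex relative entropy description whose size is independent of the exponents. In particular, one constraint of constant size certifies all the tangent inequalities of a power function. A tangent touches the graph only once, whereas an edge has two ends. We therefore split the vertices of a polygon into two classes, use a different tangent for each class, and pay for the resulting error in slope with an integrality inequality. Applied to
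\begin{equation}\label{eq:polygon}
P_{N,\alpha}=\conv\big\{(k,\;k^2-k^\alpha/\alpha)~|~k=2,\dots,N+1\big\},\qquad \alpha<1,\ \alpha\ne0,
\end{equation}
this argument gives the first two of our three results.

First, $\xcp(P_{N,1/2})=O(\log N)$ while $\xc(P_{N,1/2})=\Omega(\sqrt N/\log N)$ (Theorem~\ref{thm:polygon}). This settles the problem above. Second, if $-\alpha$ is a large integer then $P_{N,\alpha}$ is a rational polygon that has a relative entropy lift of size $O(\log N)$ and no semidefinite lift of size $o((N/\log N)^{1/4})$ (Theorem~\ref{thm:entropy}).

The lower bound for $P_{N,1/2}$ uses the irrationality of its vertices, and one may suspect that the separation is a purely arithmetic effect. Our third result shows that it is not. There are rational polytopes $P_n$, with vertices of polynomial bit size, such that $\xcp(P_n)=n^{O(1)}$ and $\xc(P_n)=2^{\Omega(n)}$ (Theorem~\ref{thm:rational}). Here the AM/GM inequality is replaced by a tangent inequality for matrices, and we need an additional device for combining certificates (Proposition~\ref{prop:glue}).

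\paragraph{Related work} The largest earlier gap for polytopes that we know of is due to Fawzi, Saunderson, and Parrilo \cite{FSP}, who found trigonometric cyclic polytopes with $\xcp=O(d\log d)$ and $\xc=\Omega(d^2)$. The classical candidates are the stable set polytopes of perfect graphs. These have linear lifts of size $n^{O(\log n)}$ \cite{Yan}, so no lower bound for them can give more than a quasi-polynomial gap. Exponential gaps are known for matrices that are not slack matrices of polytopes \cite{FMPTW} and for approximate formulations \cite{BFPS}; we compare these with our results in Section~\ref{subsec:contrast}.

Our proofs borrow several tools. The folding step in Lemma~\ref{lem:fold} goes back to \cite{BN,KP} and was applied to cyclic polytopes in \cite{BFMP}. The lower bound in Theorem~\ref{thm:polygon} adapts the dimension argument of Shoup and Smolensky \cite{SS}, which Lokam \cite{Lok} applied to square roots of primes. The lower bound in Theorem~\ref{thm:entropy} adapts the parameter counts for generic polygons in \cite{FRT,GRT}. The lower bound in Theorem~\ref{thm:rational} is a direct application of \cite{BFPS}. What is new is the construction of the small lifts.

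\subsection{Paper Outline}

Section~\ref{sec:polygons} builds lifts of polygons from AM/GM certificates. Section~\ref{sec:high} describes the construction in high dimensions. Section~\ref{sec:sep} states the separation theorems, and Section~\ref{sec:disc} lists some questions that remain. The longer proofs are in the Appendix.

\paragraph{Notation} A prime denotes transposition. The nuclear norm $\|X\|_*$ of a symmetric matrix is the sum of the absolute values of its eigenvalues. For $\nu,u\ge0$ the relative entropy is $D(\nu,u)=\nu\log(\nu/u)$, with $D(0,u)=0$ and with $D(\nu,0)=\infty$ for $\nu>0$. We describe lifts by conic constraints and linear equations in auxiliary variables. For a polytope, such a description converts to the form \eqref{eq:lift} with an additive constant change in size.

\section{AM/GM Certificates and Lifts of Polygons}\label{sec:polygons}

In this section we construct a lift of $P_{N,\alpha}$ whose size is logarithmic in $N$ and independent of $\alpha$. Throughout, $N\ge4$ and $\psi(x)=-x^\alpha/\alpha$. The function $\psi$ is decreasing, and for $x\ge2$ we have
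\begin{equation}\label{eq:curv}
0<\psi''(x)\le(1-\alpha)2^{\alpha-2}\le1 .
\end{equation}
(Primes on functions of one variable denote derivatives.)

\subsection{Tangent Lines and the AM/GM Inequality}

For $a>0$ the gap between $\psi$ and its tangent at $a$ is
\[
\psi(x)-\psi(a)-\psi'(a)(x-a)=a^{\alpha-1}x+\tfrac{1-\alpha}{\alpha}a^\alpha-\tfrac1\alpha x^\alpha .
\]
As a function of $\log x$ this is a nonnegative sum of three exponentials with exactly one negative coefficient, that is, an AM/GM-exponential in the sense of \cite{CS}. All these inequalities are enforced by a single constraint in the following cone.

\begin{definition}
For $0<\theta<1$ the \emph{AM/GM cone} is $\A_\theta=\{(u,v,w)\in\R^2_+\times\R~|~w\le u^\theta v^{1-\theta}\}$.
\end{definition}

Part $(a)$ of the next lemma is the three-term case of the relative entropy description in \cite{CS}.

\begin{lemma}\label{lem:amgm}
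Let $u,v\ge0$ and $x>0$.
\begin{enumerate}
\item[(a)] $(u,v,w)\in\A_\theta$ if and only if $\theta D(\nu,eu)+(1-\theta)D(\nu,ev)\le-w$ for some $\nu\ge0$.
\item[(b)] $(u,v,w)\in\A_{1/2}$ if and only if $\left(\begin{smallmatrix}u&z\\ z&v\end{smallmatrix}\right)\succeq0$ for some $z\ge w$.
\item[(c)] The inequality $s\ge\psi(x)$ is equivalent to $(x,1,-\alpha s)\in\A_\alpha$ if $\alpha>0$, and to $(-\alpha s,x,1)\in\A_{1/(1-\alpha)}$ if $\alpha<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=u^\theta v^{1-\theta}$. If $g>0$, the left side in $(a)$ equals $\nu\log(\nu/(eg))$, and its minimum $-g$ is attained at $\nu=g$. If $g=0$, it is finite only at $\nu=0$, where it vanishes. Part $(b)$ is the determinant test, and $(c)$ follows by rearranging.
\end{proof}

\subsection{A Lift with Two Nonlinear Constraints}

The integrality inequalities that we need have a short linear description.

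\begin{lemma}\label{lem:fold}
The set $C_m=\conv\{(k,k^2)~|~k=0,\dots,m\}$ has a description with at most $2\lceil\log_2(m+1)\rceil$ linear inequalities.
\end{lemma}

\begin{proof}
The set $C_0$ is a point. For $m\ge1$, consider the affine reflection that sends $x$ to $m-x$ and preserves $y-mx$. It exchanges $(k,k^2)$ and $(m-k,(m-k)^2)$. We claim that
\[
C_m=\{(x,y)~|~\exists(\tilde x,\tilde y)\in C_{\lfloor m/2\rfloor}\ \text{s.t.}\ \tilde x\le x\le m-\tilde x,\ \ y-mx=\tilde y-m\tilde x\}.
\]
The right side is convex and contains the generators of $C_m$. Each of its points lies between a point of $C_{\lfloor m/2\rfloor}$ and the reflection of that point, and both belong to $C_m$. The lemma follows by induction.
\end{proof}

\begin{proposition}\label{prop:polygon}
The polygon $P_{N,\alpha}$ has a description with $O(\log N)$ linear inequalities and two constraints in an AM/GM cone. The implied constant is independent of $\alpha$.
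\end{proposition}

\begin{proof}
Let $\phi(x)=x^2+\psi(x)$. Since $\phi$ is strictly convex, the edges of $P_{N,\alpha}$ are the $N-1$ lower edges that join consecutive points $(k,\phi(k))$, and one upper edge. For $j=0,1$ define the compact convex sets
\begin{align*}
Q_j&=\conv\{(k,k^2)~|~2\le k\le N+1,\ k\equiv j \bmod 2\},\\
K_j&=\{(x,y+s)~|~(x,y)\in Q_j,\ \psi(x)\le s\le\psi(2)\}.
\end{align*}
Each $Q_j$ is an affine image of some $C_m$ with $m\le N$. By Lemmas~\ref{lem:amgm} and~\ref{lem:fold}, $K_j$ is described by $O(\log N)$ linear inequalities and one AM/GM constraint. Every vertex of $P_{N,\alpha}$ lies in $K_0\cup K_1$.

We show that each lower edge inequality is valid on $K_j$. One end of the edge has an abscissa $a\equiv j \bmod 2$. The slope of the edge is $\phi'(a)+\eta$, where $|\eta|\le\frac12\max_{x\ge2}\phi''(x)\le\frac32$ by \eqref{eq:curv}. The slack of the edge inequality at $(x,y+s)\in K_j$ is therefore
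\begin{equation}\label{eq:cert}
\big[s-\psi(a)-\psi'(a)(x-a)\big]+\big[y-2ax+a^2-\eta(x-a)\big].
\end{equation}
The first bracket is nonnegative by the AM/GM inequality. The second is affine in $(x,y)$, and at a generator $(k,k^2)$ of $Q_j$ it equals $(k-a)(k-a-\eta)$. This is nonnegative because $k-a$ is even and $|\eta|<2$.

Consequently, $P_{N,\alpha}$ is the intersection of $\conv(K_0\cup K_1)$ with the half-plane of the upper edge. We describe this convex hull as in \cite{Bal}: multiply the constant terms in the description of $K_j$ by a variable $\lambda_j\ge0$, require $\lambda_0+\lambda_1=1$, and add the two resulting points. If $\lambda_j=0$, the $j$th point is a recession direction of the compact set $K_j$, and hence it is zero. So this description is exact.
\end{proof}

\begin{example}
Let $\alpha=\frac12$, and let $k-a$ be even. The slack of the vertex with abscissa $k$ against the edge over $[a,a+1]$ is
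\[
\frac{(\sqrt k-\sqrt a)^2}{\sqrt a}+(k-a)(k-a-\eta),\qquad \eta=1+\frac1{\sqrt a}-2(\sqrt{a+1}-\sqrt a).
\]
The irrational number $\sqrt k$ enters only through the first term, which is a two-term AM/GM inequality.
\end{example}

\section{From Polygons to Polytopes of High Dimension}\label{sec:high}

In $\R^d$ there are $2^d$ parity classes, so the preceding argument cannot be applied to each coordinate. Instead, we cover the domain by $d+1$ classes of small separated boxes and use a polyhedral model on each box. For a given facet and class, linear programming duality supplies an exact certificate on one box, and a tangent inequality supplies a certificate with room to spare on the others. We first explain how to combine two certificates of this kind.

\subsection{Combining a Local and a Global Certificate}

We regard a matrix as a real function $S(u,v)$ of a row index and a column index, and we allow infinite index sets. \emph{Products of such matrices are entrywise}, and a scalar stands for a constant matrix. The \emph{nonnegative rank} $\rkn(S)$ is the least $r$ such that $S(u,v)=a(u)'b(v)$ with $a(u),b(v)\in\R^r_+$. The \emph{psd rank} $\rkp(S)$ is the least $r$ such that $S(u,v)=\tr(A(u)B(v))$ with positive semidefinite $r\times r$ factors. We use the following elementary rules \cite{FGPRT}:
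\begin{enumerate}
\item[(R1)] $\rkp(S)\le\rkn(S)$, and $\rkn(S)$ is at most the number of distinct rows or columns of $S\ge0$.
\item[(R2)] Both ranks are subadditive and submultiplicative. In particular, they are subadditive over partitions of a matrix into blocks.
\item[(R3)] $\rkp(F^2)\le\mathrm{rank}(F)$. Hence a positive semidefinite quadratic form in $p$ matrices of rank at most $R$ has psd rank at most $p^2R$.
\end{enumerate}

Let $H$ be the matrix of Hamming distances on $\{0,1\}^m$. We would like to distinguish the cases $H=0$ and $H\ge1$, but the indicator of $H=0$ has psd rank $2^m$. The next lemma, proved in Appendix~\ref{app:mult}, provides a substitute.

\begin{lemma}\label{lem:mult}
For $m\ge2$ and $0<\delta\le1$ there is a matrix $\Theta$ on $\{0,1\}^m\times\{0,1\}^m$ such that
\[
\Theta,\qquad 1-\Theta,\qquad (1-\Theta)(H-1),\qquad \delta(1-\Theta)-\Theta H
\]
are all nonnegative and have psd rank $(m/\delta)^{O(1)}$.
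\end{lemma}

\begin{proposition}\label{prop:glue}
Let the rows and columns of a matrix $S$ carry labels in $\{0,1\}^m$, and let $H$ be the Hamming distance between the labels. Let $0<\sigma\le C$ and $R\ge1$. If $S+CH$ and $S+\sigma-2\sigma H$ are nonnegative and have psd rank at most $R$, then $\rkp(S)\le R\,(mC/\sigma)^{O(1)}$.
\end{proposition}

\begin{proof}
Take $\Theta$ from Lemma~\ref{lem:mult} with $\delta=\sigma/C$, and apply (R2) to the identity
\[
S=\Theta\,(S+CH)+(1-\Theta)(S+\sigma-2\sigma H)+2\sigma(1-\Theta)(H-1)+C\big[\delta(1-\Theta)-\Theta H\big].\qedhere
\]
\end{proof}

\subsection{A Polyhedral Approximation of the Nuclear Norm}\label{subsec:Pn}

Let $n\ge2$, $d=n(n+1)/2$, and $\epsilon=n^{-2}$. For $x\in[0,1]^d$, let $X(x)$ be the symmetric $n\times n$ matrix whose upper triangular entries are the coordinates of $x/n$. Its operator norm is at most $1$.

\paragraph{A smooth approximation} Write $\sqrt{1-y}=1-\sum_{j\ge1}a_jy^j$, and let $s_k(y)=1-\sum_{j=1}^ka_jy^j$. The $a_j$ are positive rationals with sum $1$. They satisfy $2(j+1)a_{j+1}=(2j-1)a_j$ and $\sum_{j>k}a_j=4^{-k}\binom{2k}{k}\le k^{-1/2}$. Thus
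\begin{equation}\label{eq:sqrt}
\sqrt{1-y}\le s_k(y)\le\min\{1,\ \sqrt{1-y}+k^{-1/2}\}\qquad(0\le y\le1).
\end{equation}
Fix $k=18n^6+1$ and $p(t)=s_k(1-t^2)$. The recurrence gives $p''(t)=2k(2k-1)a_k(1-t^2)^{k-1}$. As $k$ is odd, $p$ is convex on $\R$. Define
\[
\Psi(x)=\tr\,p(X(x)),\qquad \Phi(x)=\Psi(x)+\kappa\|x\|_2^2,\qquad \kappa=\epsilon/(3d).
\]
By \eqref{eq:sqrt}, $0\le\Phi(x)-\|X(x)\|_*\le2\epsilon/3$ on the cube. Lemmas~\ref{lem:klein} and~\ref{lem:tame} in the Appendix show that $\Psi$ is convex, and that some integer $\Lambda=n^{O(1)}$ bounds both the operator norm of $\nabla^2\Phi$ and the third partial derivatives of $\Phi$ on the cube. Set
\[
M=128\Lambda d^6/\kappa\in\Z,\qquad h=1/M,\qquad \tau=\kappa h^2/32 .
\]

\paragraph{Local models} Let $\Xi=[-1,1]\cap h^2\Z$ and $q(t)=\max_{\xi\in\Xi}(2\xi t-\xi^2)$, so that $0\le t^2-q(t)\le h^4$ for $|t|\le1$. For $c\in[0,1]^d$ define
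\[
L(c)=s_{M^2}\Big(I-\frac{\nabla^2\Phi(c)}{2\Lambda}\Big),\qquad
g_c(x)=\Phi(c)+\nabla\Phi(c)'(x-c)+\Lambda\sum_{i=1}^dq\big([L(c)(x-c)]_i\big).
\]
The function $g_c$ is convex and piecewise affine. By \eqref{eq:sqrt}, $\|L(c)\|\le1$ and $\|\Lambda L(c)^2-\frac12\nabla^2\Phi(c)\|\le2\Lambda h$. Suppose that $x$ is in the cube and $\|x-c\|_\infty\le dh$. Adding the Taylor remainder, the error in $L(c)$, and the error in $q$, we obtain
\begin{equation}\label{eq:local}
|g_c(x)-\Phi(x)|\le\Lambda d^6h^3+2\Lambda d^3h^3+\Lambda dh^4\le4\Lambda d^6h^3=\tau .
\end{equation}

\paragraph{The polytope} For $j=0,\dots,d$, let $Z_j$ be the set that remains when the open intervals $(lh,(l+1)h)$ with $l\equiv j \bmod (d+1)$ are deleted from $[0,1]$. Its components are closed intervals, possibly single points, of length at most $dh$ and at mutual distance at least $h$. A \emph{box} of class $j$ is a product of $d$ such components. Each coordinate of a point excludes at most one class, so the sets $Z_j^d$ cover the cube. For $x\in Z_j^d$, let $c^{(j)}(x)$ be the lowest corner of the box that contains $x$. Our polytope is
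\begin{equation}\label{eq:Pn}
P_n=\conv\bigcup_{j=0}^d\big\{(x,t)~|~x\in Z_j^d,\ \ g_{c^{(j)}(x)}(x)\le t\le n+1\big\}.
\end{equation}
Each of the finitely many boxes contributes a polytope. That polytope is the projection of a system of $n^{O(1)}$ linear inequalities whose coefficients are rationals with $n^{O(1)}$ bits. Hence $P_n$ is a polytope, and its vertices are rational with $n^{O(1)}$ bits. From \eqref{eq:local} and the convexity of the nuclear norm,
\begin{equation}\label{eq:sandwich}
\{(x,t)~|~x\in[0,1]^d,\ \|X(x)\|_*+\epsilon\le t\le n+1\}\ \subseteq\ P_n\ \subseteq\ \{(x,t)~|~t\ge\|X(x)\|_*-\epsilon\}.
\end{equation}

\section{Separations between Families of Lifts}\label{sec:sep}

We now pair these constructions with lower bounds, and we compare the results with the separations known for other objects.

\subsection{Exponential Gaps for Polygons and for Rational Polytopes}

\paragraph{Polygons} The vertices of a linear lift are rational functions of low degree in the data of the lift. A small linear lift therefore cannot produce many independent square roots.

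\begin{theorem}\label{thm:polygon}
The $N$-gon $P=\conv\{(k,k^2-2\sqrt k)~|~k=2,\dots,N+1\}$ has a description with $O(\log N)$ linear inequalities and two $2\times2$ semidefinite constraints. Moreover,
\[
\xcp(P)=O(\log N)\qquad\text{and}\qquad \xc(P)=\Omega(\sqrt N/\log N).
\]
\end{theorem}

The size of the lift in Proposition~\ref{prop:polygon} does not depend on the exponent. Letting the exponent grow gives a separation one level higher.

\begin{theorem}\label{thm:entropy}
For every $N$ there is a $\gamma_0(N)$ such that the following holds for all integers $\gamma\ge\gamma_0(N)$, with absolute implied constants. The rational $N$-gon $P=\conv\{(k,k^2+k^{-\gamma}/\gamma)~|~k=2,\dots,N+1\}$ has a description with $O(\log N)$ linear inequalities and four scalar relative entropy terms, and $\xcp(P)=\Omega((N/\log N)^{1/4})$.
\end{theorem}

\paragraph{Note} Chandrasekaran and Shah \cite{CS} suggested that some semialgebraic sets have shorter descriptions by relative entropy constraints than by semidefinite ones. Theorem~\ref{thm:entropy} shows that this happens even among polygons. Size here counts constraints, as usual, and not the bits of their coefficients.

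\paragraph{Rational polytopes} Our last result involves neither irrational numbers nor numbers of large bit size.

\begin{theorem}\label{thm:rational}
The polytopes $P_n\subset\R^{n(n+1)/2+1}$ of \eqref{eq:Pn} have rational vertices of bit size $n^{O(1)}$, and
\[
\xcp(P_n)=n^{O(1)}\qquad\text{and}\qquad\xc(P_n)=2^{\Omega(n)}.
\]
\end{theorem}

\paragraph{Remarks} The lower bound in Theorem~\ref{thm:rational} holds for every polytope that satisfies \eqref{eq:sandwich}. In terms of the size $r$ of our semidefinite lifts, Theorem~\ref{thm:polygon} gives $\xc\ge2^{\Omega(r)}$, and Theorem~\ref{thm:rational} gives $\xc\ge2^{r^c}$ for a constant $c>0$ that we have not tried to optimize.

\subsection{Contrast with Separations for Matrices and Approximations}\label{subsec:contrast}

The matrix $(1-a'b)^2$, indexed by $a,b\in\{0,1\}^n$, has psd rank at most $n+1$ and nonnegative rank $2^{\Omega(n)}$ \cite{FMPTW}. A robust form of this bound yields a small spectrahedron that no small linear program approximates well \cite{BFPS}. These results do not separate lifts of polytopes. The matrix records only some of the valid inequalities of a polytope, and the spectrahedron is curved. Replacing the spectrahedron by a polyhedral approximation creates new facets, each of which needs an exact certificate. The content of Theorem~\ref{thm:rational} is that the approximation can be chosen so that one small semidefinite program certifies all of them.

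\section{Discussion}\label{sec:disc}

We close with three questions that our results leave open.

\paragraph{Polytopes with $0/1$ vertices} Our polytopes are designed for the separation, and they are not $0/1$ polytopes. We do not know whether an exponential gap occurs in that class.

\paragraph{The extreme gap} Let $F(r)$ be the largest value of $\xc(P)$ over polytopes with $\xcp(P)\le r$. Theorem~\ref{thm:polygon} and \cite{FS} place $\log F(r)$ between $\Omega(r)$ and $O(r^2)$. It would be interesting to determine its order of growth.

\paragraph{Other convex sets} Our construction uses explicit polynomial approximations of the nuclear norm. Can every compact set with a small semidefinite lift be approximated well by a rational polytope whose semidefinite lift is only polynomially larger?

\appendix
\section{Appendix}

We first state the two results on factorizations that we quote. We then prove Theorems~\ref{thm:polygon} and~\ref{thm:entropy}, Lemma~\ref{lem:mult}, and Theorem~\ref{thm:rational}.

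\subsection{Factorization Theorems}

The \emph{slack matrix} of a polytope lists the slack of each facet inequality at each vertex.

\begin{theorem}[\cite{Yan,GPT,FMPTW}]\label{thm:fact}
If $P$ is a polytope of positive dimension with slack matrix $S$, then $\xc(P)=\rkn(S)$ and $\xcp(P)=\rkp(S)$.
\end{theorem}

Points of $P$ are convex combinations of vertices, and affine functions that are nonnegative on $P$ are nonnegative combinations of facet slacks. So every matrix of slacks of valid inequalities at points of $P$ has nonnegative rank at most $\xc(P)$.

\begin{theorem}[\cite{BFPS}]\label{thm:udisj}
Fix $\rho\ge1$. Let $S$ be a nonnegative matrix indexed by $a,b\in\{0,1\}^n$, with $S(a,b)=\rho$ if $a'b=0$ and $S(a,b)=\rho-1$ if $a'b=1$. Then $\rkn(S)=2^{\Omega(n)}$.
\end{theorem}

\subsection{Proofs of Theorems~\ref{thm:polygon} and~\ref{thm:entropy}}

The upper bounds follow from Proposition~\ref{prop:polygon} and Lemma~\ref{lem:amgm}, with $\alpha=\frac12$ and $\alpha=-\gamma$ respectively. For the lower bounds, let $p_1,\dots,p_m$ be the primes up to $N+1$. By Chebyshev's estimate, $m=\Omega(N/\log N)$.

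\begin{proof}[Lower bound in Theorem~\ref{thm:polygon}]
Let $r=\xc(P)\le N$, and write $P=\pi(\{z\in\R^r_+~|~Az=b\})$, where $A$ has at most $r$ rows. Let $\omega$ be the list of entries of $A$, $b$, and $\pi$. It has length at most $r(r+3)$. Each vertex of $P$ is the image of a vertex of the pointed polyhedron $\{z\ge0~|~Az=b\}$. By Cramer's rule, we can therefore write
\[
\sqrt{p_i}=F_i(\omega)/G_i(\omega),\qquad G_i(\omega)\ne0,
\]
where $F_i$ and $G_i$ are polynomials over $\Q$ of degree at most $r+1$. For $I\subseteq\{1,\dots,m\}$ consider the numbers
\[
\prod_{i\in I}F_i(\omega)\prod_{i\notin I}G_i(\omega)=\Big(\prod_{i=1}^mG_i(\omega)\Big)\prod_{i\in I}\sqrt{p_i}.
\]
They are linearly independent over $\Q$, since the square roots of distinct squarefree integers are. They also lie in the rational span of the monomials in $\omega$ of degree at most $m(r+1)$. Hence $2^m\le(m(r+1)+1)^{r(r+3)}$, which gives $r^2=\Omega(N/\log^2N)$.
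\end{proof}

\begin{proof}[Lower bound in Theorem~\ref{thm:entropy}]
We may assume that $m\ge5$. Let $r$ be the largest integer with $r^2(r^2+3)<m$. A planar set $K$ with a semidefinite lift of size at most $r$ is specified by $r^2(r^2+3)$ real parameters: a base point and $r^2$ spanning vectors for $\mathcal L$, and the map $\pi$. Whenever the minima exist, associate to $K$ the vector
\[
\big(\min\{t~|~(p_i,t)\in K\}-p_i^2\big)_{i=1}^m\in\R^m .
\]
By quantifier elimination this is a semialgebraic function of the parameters. Its image has dimension less than $m$, and so it lies in the zero set of a nonzero polynomial $F(z)=\sum_\beta f_\beta z^\beta$ \cite[Section 2.8]{BCR}. The polynomial $F$ depends only on $N$. If $\xcp(P)\le r$, it follows that
\[
\sum_\beta f_\beta\,\gamma^{-\|\beta\|_1}\Big(\prod_ip_i^{\beta_i}\Big)^{-\gamma}=0 .
\]
The integers $\prod_ip_i^{\beta_i}$ are distinct. As $\gamma\to\infty$, the nonzero term with the smallest such integer dominates the others. Thus the equation fails for all large $\gamma$, and $\xcp(P)>r$.
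\end{proof}

\subsection{Proof of Lemma~\ref{lem:mult}}\label{app:mult}

We encode both strings by an expander code \cite{SiSp} and let $\Theta$ be the probability that a short random walk \cite{AKS} sees no difference between the codewords. The usual analyses of these two devices are spectral, and we write them as identities among matrices of small psd rank. In this proof a matrix is \emph{small} if it is nonnegative and has psd rank $(m/\delta)^{O(1)}$. By (R2), sums of polynomially many small matrices are small, and so are products of boundedly many.

\paragraph{The code} Fix a sufficiently large even constant $d_0$. By the Gilbert--Varshamov bound, there is a binary linear code of length $d_0$, dimension at least $3d_0/4$, and distance at least $0.04\,d_0$. By \cite{Fri}, there is a simple $d_0$-regular graph $(V,E)$ with $2m\le|E|=O(m)$ whose random walk matrix $A$ has all nontrivial eigenvalues in $[-0.01,0.01]$. Give $\R^V$ the inner product $\langle f,g\rangle=\mathbb E_vf_vg_v$, where $\mathbb E$ denotes a uniform average. The following quadratic forms in $f$ are then positive semidefinite:
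\begin{equation}\label{eq:forms}
\langle\ones,f\rangle^2+0.01\|f\|^2-\langle f,Af\rangle,\qquad
\langle\ones,f\rangle^2+0.01\|f\|^2-\|Af\|^2 .
\end{equation}
Consider the vectors in $\mathbb F_2^E$ whose restriction to the edges at each vertex lies in the short code. They form a space of dimension at least $|E|-|V|d_0/4=|E|/2\ge m$. Choose a linear encoding of $\mathbb F_2^m$ into this space such that $m$ of the edges carry the message bits.

For a pair of strings, let $z_e\in\{0,1\}$ indicate that their codewords differ on the edge $e$. Let $s_v=\max_{e\ni v}z_e$, $b_v=1-s_v$, and $w=\mathbb E_vs_v=\|s\|^2$. Each of these quantities is a matrix indexed by the pair of strings. Call a matrix \emph{local} if it is a function of $O(\log(m/\delta))$ of the $z_e$. A local matrix has polynomially many distinct rows. So it has polynomial rank, and it is small if it is nonnegative. Now
\begin{equation}\label{eq:dist}
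w(w-0.03)=\big[w^2+0.01w-\langle s,As\rangle\big]+\mathbb E_{uv\in E}\big[s_us_v-z_{uv}\big]+\mathbb E_v\Big[\frac1{d_0}\sum_{e\ni v}z_e-0.04\,s_v\Big].
\end{equation}
The first bracket is small by \eqref{eq:forms} and (R3). The other brackets are local and nonnegative, the last one because $z$ is itself a codeword. Thus $w(w-0.03)$ is small.

\paragraph{The walk} Let $T=O(\log(m/\delta))$ satisfy $2|E|\,0.98^T\le\delta$. For $t\le T$ define
\[
f^{(0)}=b,\qquad f^{(t+1)}_v=b_v\,(Af^{(t)})_v,\qquad \Theta_t=\|f^{(t)}\|^2,\qquad\Theta=\Theta_T .
\]
Each $f^{(t)}_v$ is an average of $d_0^t$ local matrices, so it has polynomial rank. Moreover, $\Theta_t$ is the probability that two independent $t$-step walks from a common uniformly random vertex visit only vertices with $s_v=0$. There are polynomially many pairs of walks. Hence $\Theta_t$, $1-\Theta$, and $1-\Theta-w$ are averages of polynomially many nonnegative local matrices, and they are small.

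Write $f=f^{(t)}$ for $t<T$. Since $\langle b,f\rangle=\langle\ones,f\rangle$ and $\|b\|^2=1-w$, Lagrange's identity gives
\[
(1.01-w)\Theta_t-\Theta_{t+1}
=\tfrac12\,\mathbb E_{u,v}(b_uf_v-b_vf_u)^2+\big[\langle\ones,f\rangle^2+0.01\|f\|^2-\|Af\|^2\big]+\mathbb E_v\big(s_v(Af)_v\big)^2 .
\]
This matrix is small by \eqref{eq:forms} and (R3). Multiplying it by $w$ and adding $\Theta_t\,w(w-0.03)$, we find that $0.98\,w\Theta_t-w\Theta_{t+1}$ is small. Sum these matrices with weights $0.98^{T-1-t}$, and add $0.98^T(w-w\Theta_0)=0.98^Tw^2$. This shows that $0.98^Tw-w\Theta$ is small.

Next, the matrix
\[
2|E|w-H=\sum_v\Big(d_0s_v-\sum_{e\ni v}z_e\Big)+\Big(2\sum_ez_e-H\Big)
\]
is small, because $H$ is the sum of $m$ of the $z_e$. With $\delta_1=2|E|\,0.98^T\le\delta$ we have
\[
\delta(1-\Theta)-\Theta H=(\delta-\delta_1)(1-\Theta)+\delta_1(1-\Theta-w)+2|E|\,(0.98^Tw-w\Theta)+\Theta\,(2|E|w-H).
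\]
So the fourth matrix of the lemma is small.

\paragraph{The third matrix} The matrix $1-\Theta$ is an average of polynomially many local matrices of the form $1-\prod_l(1-z_{e_l})=\sum_lz_{e_l}\prod_{i<l}(1-z_{e_i})$. It therefore suffices to show that $z_e(H-1)$ is small for each edge $e$. We use the binary search for parity of Karchmer and Wigderson \cite{KW}, whose connection with nonnegative rank appears in \cite{Hru}.

For $I\subseteq\{1,\dots,m\}$, let $\chi_I\in\{0,1\}$ be the parity of the number of positions in $I$ at which the two strings differ. As the encoding is linear, each $z_e$ equals some $\chi_I$, and $\chi_\emptyset=0$. For a single position, $\chi_{\{i\}}(H-1)=\sum_{l\ne i}\chi_{\{i\}}\chi_{\{l\}}$ has nonnegative rank at most $4m$. If $I$ is split into halves $J$ and $K$, then
\[
\chi_I(H-1)=(1-\chi_K)\,\chi_J(H-1)+(1-\chi_J)\,\chi_K(H-1),
\]
and $1-\chi_J$ and $1-\chi_K$ have nonnegative rank at most $2$. By induction, $\rkn(\chi_I(H-1))\le4^{\lceil\log_2m\rceil}\cdot4m$. \qed

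\subsection{Proof of Theorem~\ref{thm:rational}}

In this subsection, \emph{polynomial} means $n^{O(1)}$, and a matrix is \emph{small} if it is nonnegative and has polynomial psd rank. We need two facts about the functions of Section~\ref{subsec:Pn}. The first takes the place of the AM/GM inequality in \eqref{eq:cert}, and it rests on the standard identity behind Klein's trace inequality.

\begin{lemma}\label{lem:klein}
The matrix $B(x,y)=\Psi(x)-\Psi(y)-\nabla\Psi(y)'(x-y)$ is small. In particular, $\Psi$ is convex.
\end{lemma}

\begin{proof}
Let $(\lambda_i,u_i)$ and $(\mu_j,v_j)$ be the eigenvalues and orthonormal eigenvectors of $X(x)$ and $X(y)$. Then
\[
B(x,y)=\sum_{i,j=1}^n\big[p(\lambda_i)-p(\mu_j)-p'(\mu_j)(\lambda_i-\mu_j)\big]\,(u_i'v_j)^2 .
\]
For fixed $\mu_j$ the bracket is a nonnegative polynomial of degree $2k$ in the single variable $\lambda_i$, and hence a sum of squares. Its Gram matrix gives a psd factorization of size $k+1$. By (R2) and (R3), $\rkp(B)\le n^3(k+1)$.
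\end{proof}

\begin{definition}
A function $f$ on $[0,1]^d$ is \emph{tame} if it is polynomially bounded and, for a polynomial $R$,
\[
f(c)-f(\bar c)=\sum_{i=1}^d\sum_{l=1}^R(c_i-\bar c_i)\,u_{il}(c)\,v_{il}(\bar c)\qquad\text{with }|u_{il}|,|v_{il}|\le1 .
\]
\end{definition}

It is equivalent to allow polynomially bounded $u_{il}$ and $v_{il}$, since terms can be rescaled and repeated.

\begin{lemma}\label{lem:tame}
The partial derivatives of $\Phi$ of order at most three are tame, and so are the entries of $L$.
\end{lemma}

\begin{proof}
The constant $1$ and the coordinate functions are tame. So is a linear combination of polynomially many tame functions with polynomially bounded coefficients. Next, let $F_1,\dots,F_m$ be polynomially many matrix-valued functions of polynomial size with tame entries. Suppose that all but boundedly many of them have operator norm at most $1$ on the cube. Then the entries of the ordinary matrix product $F=F_1\cdots F_m$ are tame, because
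\[
F(c)-F(\bar c)=\sum_{l=1}^m(F_1\cdots F_{l-1})(c)\,\big[F_l(c)-F_l(\bar c)\big]\,(F_{l+1}\cdots F_m)(\bar c)
\]
and all the partial products are polynomially bounded.

We have $\Psi=n-\sum_{j\le k}a_j\tr\,Y^j$, where $Y=I-X(x)^2$ has norm at most $1$. A derivative of $Y^j$ of order at most three is a sum of at most $k^3$ products. In each product, at most three factors are derivatives of $Y$ and the rest equal $Y$. This proves the first claim, which does not involve $\Lambda$ or $M$. The second claim follows in the same way, since $I-\nabla^2\Phi/(2\Lambda)$ has tame entries and norm at most $1$.
\end{proof}

\paragraph{The upper bound} By Theorem~\ref{thm:fact} we must show that the slack matrix of $P_n$ is small. The polytope $P_n$ lies in $[0,1]^d\times(-\infty,n+1]$ and contains $[0,1]^d\times\{n+1\}$. Apart from the top facet and the $2d$ vertical facets, its facets are therefore given by inequalities $t\ge\ell(x)$ with $\ell$ affine. By \eqref{eq:local}, each such $\ell$ satisfies $\ell\le\Phi+\tau$ on the cube. The slacks $n+1-\ell(x)$ at the top vertices are nonnegative affine functions on the cube, so they form a block of nonnegative rank at most $2d$.

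Every other vertex has the form $(x,g_{c^{(j)}(x)}(x))$ for one of the $d+1$ classes $j$. Fix a class, and write $Z=Z_j$ and $c=c^{(j)}(x)$. It remains to show that the nonnegative matrix
\[
S(x,\ell)=g_c(x)-\ell(x),\qquad x\in Z^d,
\]
is small. For each column $\ell$, let $y$ minimize $\Phi-\ell$ over the cube. Let $\bar c_i$ be the left endpoint of a component of $Z$ nearest to $y_i$. Every other component of $Z$ is then at distance at least $h/2$ from $y_i$.

Put $\Delta_i=1$ if $c_i\ne\bar c_i$ and $\Delta_i=0$ otherwise, and let $\Delta=\sum_i\Delta_i$. Label the row $x$ by $c$ and the column $\ell$ by $\bar c$, encoding each coordinate as a standard basis vector of length $M+1$. The labels have length $d(M+1)$, and their Hamming distance is $H=2\Delta$. We verify the two hypotheses of Proposition~\ref{prop:glue} with $\sigma=2\tau$.

\emph{The global certificate.} Let $a(x)=\Phi(y)+\nabla\Phi(y)'(x-y)-\ell(x)$. The first-order optimality condition at $y$ gives $a(x)\ge\Phi(y)-\ell(y)\ge-\tau$ on the cube. Since $2\sigma H=\kappa h^2\Delta/4$, we have
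\[
S+\sigma-2\sigma H=\big[g_c(x)-\Phi(x)+\tau\big]+\big[a(x)+\tau\big]+B(x,y)+\kappa\sum_{i=1}^d\Big[(x_i-y_i)^2-\frac{h^2}4\Delta_i\Big].
\]
The first term is nonnegative by \eqref{eq:local} and depends only on the row. The second is a nonnegative affine function on the cube. The third is small by Lemma~\ref{lem:klein}.

For the $i$th summand of the last term, group the rows by the component $[u,v]$ of $Z$ that contains $x_i$. There are at most $M+1$ groups. On each group the summand is a quadratic polynomial in $x_i$ that is nonnegative on $[u,v]$. On that interval it is a sum of squares of affine functions plus a nonnegative multiple of $(x_i-u)(v-x_i)$, so the block has psd rank at most $3$. Hence $S+\sigma-2\sigma H$ is small.

\emph{The local certificate.} For probability vectors $\lambda=(\lambda_1,\dots,\lambda_d)$ on $\Xi$, define
\[
G(c,x,\lambda)=\Phi(c)+\nabla\Phi(c)'(x-c)+\Lambda\sum_{i=1}^d\sum_{\xi\in\Xi}\lambda_{i\xi}\big(2\xi[L(c)(x-c)]_i-\xi^2\big).
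\]
This function is affine in $x$ and in $\lambda$, and its maximum over $\lambda$ is $g_c(x)$. We know that $g_{\bar c}\ge\ell$ on the box with corner $\bar c$. The minimax theorem then gives a $\lambda$, depending only on the column, such that $G(\bar c,\cdot,\lambda)\ge\ell$ on that box. Write $S=S_1+S_2+S_3$, where
\[
S_1=g_c(x)-G(c,x,\lambda),\qquad S_2=G(c,x,\lambda)-G(\bar c,x,\lambda),\qquad S_3=G(\bar c,x,\lambda)-\ell(x).
\]
We treat the three terms in turn.
\begin{enumerate}
\item[(i)] The numbers $t_i=[L(c)(x-c)]_i$ depend only on the row, and $S_1=\Lambda\sum_{i,\xi}\lambda_{i\xi}\,[q(t_i)-2\xi t_i+\xi^2]$. Thus $\rkn(S_1)\le d|\Xi|$.

\item[(ii)] By Lemma~\ref{lem:tame} and the product rule in its proof, $G(\cdot,x,\lambda)$ is a combination of polynomially many fixed tame functions. Each coefficient is a polynomially bounded function of $x$ times a polynomially bounded function of $\lambda$. Consequently,
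\[
S_2=\sum_{i=1}^d\sum_{l=1}^R(c_i-\bar c_i)\,u_{il}(x)\,v_{il}(\ell),\qquad
S_2+R\Delta=\sum_{i,l}\Delta_i\big[1+(c_i-\bar c_i)\,u_{il}(x)\,v_{il}(\ell)\big],
\]
with $R$ polynomial and $|u_{il}|,|v_{il}|\le1$. Split each summand on the right into at most $(M+1)^2$ blocks according to $(c_i,\bar c_i)$. A nonzero block has the form $1+uv=\frac12(1+u)(1+v)+\frac12(1-u)(1-v)$, where $u$ depends on the row, $v$ depends on the column, and $|u|,|v|\le1$. So $S_2+R\Delta$ is small.

\item[(iii)] We have $S_3\ge0$ when $\Delta=0$. Since $G$ is polynomially bounded and $\ell\le\Phi+\tau$, we also have $S_3\ge-R_1$ everywhere, for a polynomial $R_1\ge1$. Hence $S_3+R_1\Delta\ge0$ on the product set $Z^d$. For a fixed column this function is a sum of $d$ functions of the individual coordinates $x_i$, each affine on every component of $Z$. Their minima over $Z$ have a nonnegative sum, so after redistributing constants we may take all $d$ functions to be nonnegative. It follows that $\rkn(S_3+R_1\Delta)\le2d(M+1)$.
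\end{enumerate}
Therefore $S+CH$ is small for $C=(R+R_1)/2$. The quantities $d(M+1)$, $C$, and $1/\sigma$ are all polynomial, and Proposition~\ref{prop:glue} shows that $S$ is small.

\paragraph{The lower bound} For $a,b\in\{0,1\}^{n-1}$, put $\hat a=(1,-a)$ and $\hat b=(1,b)$. Choose $x_b\in\{0,1\}^d$ with $X(x_b)=\hat b\hat b'/n$. The point $(x_b,\tr\,X(x_b)+\epsilon)$ lies in $P_n$ by \eqref{eq:sandwich}. The matrix $W_a=I-\frac2n\hat a\hat a'$ has operator norm at most $1$, so \eqref{eq:sandwich} also shows that $t-\tr(W_aX(x))+\epsilon\ge0$ is valid on $P_n$. The slack of this inequality at that point is
\[
2\epsilon+\frac2{n^2}(\hat a'\hat b)^2=\frac2{n^2}\big[1+(1-a'b)^2\big].
\]
Theorem~\ref{thm:udisj} with $\rho=2$ and the remark after Theorem~\ref{thm:fact} give $\xc(P_n)=2^{\Omega(n)}$. The statement about bit size was proved after \eqref{eq:Pn}. \qed

\end{document}
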